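\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\ve}{\varepsilon}

\title[Loss of uniqueness for the Boltzmann equation]
{Loss of uniqueness in finite time for the cutoff Boltzmann equation with $L^p$ initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cutoff Boltzmann equation in three dimensions for all soft potentials $-3<\gamma<0$. For every finite $p$ we construct a compactly supported datum in $L^p_{x,v}$ whose solution is unique up to a positive time and then branches into a continuum of solutions. All of them have integrable gain and loss terms, and satisfy the local conservation laws and the entropy inequality. Thus no finite Lebesgue exponent ensures uniqueness for large data. We also obtain instantaneous non-uniqueness in $L^s_{x,v}$ for every $s<6/(3+\gamma)$. For $\gamma\le-1$ this bound is the exponent of the Strichartz well-posedness theory. The main tool is a system of thin fast beams, arranged along Besicovitch sets, which acts on a cold gas as a filter in phase space.
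\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the uniqueness of non-negative solutions of
\begin{equation}\label{E:Cauchy}
\left\{
\begin{aligned}
&\partial_t f+v\cdot\nabla_x f=Q(f,f)=Q^+(f,f)-fL(f),\\
&f(0,x,v)=f_0(x,v),
\end{aligned}
\right.
\end{equation}
where $(x,v)\in\R^3\times\R^3$. The symmetrized gain term and the collision frequency are
\[
Q^+(f,g)=\frac12\iint (f'g'_*+g'f'_*)B\,d\omega dv_*,\qquad L(f)=\iint f_*B\,d\omega dv_*.
\]
Primes and stars denote evaluation at $v_*$ and at
\[
v'=v-[\omega\cdot(v-v_*)]\omega,\qquad v_*'=v_*+[\omega\cdot(v-v_*)]\omega.
\]
Let $\vartheta\in[0,\pi/2]$ be the angle between $\omega\in S^2$ and $v-v_*$. We assume throughout that, for some $c_0>0$,
\begin{equation}\label{D:kernel}
B=|v-v_*|^\gamma b(\cos\vartheta),\qquad -3<\gamma<0,\qquad c_0z\le b(z)\le c_0^{-1}z .
\end{equation}
We abbreviate $D=\partial_t+v\cdot\nabla_x$, $Q(f)=Q(f,f)$ and $Q^+(f)=Q^+(f,f)$.

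\subsection{Short review}
DiPerna and Lions~\cite{DL89,DL91} proved that every datum with $\int f_0(1+|x|^2+|v|^2+|\log f_0|)<\infty$ has a global renormalized solution. This solution is mild, conserves mass and satisfies the entropy inequality. Uniqueness requires more information, such as the pointwise bounds of~\cite{KS78,IS84} or the existence of a strong solution~\cite{Lio94}.

A theory in Lebesgue spaces has been built on dispersive estimates, see~\cite{Ars11,CDP21}. He and Jiang~\cite{HJ22} proved global well-posedness for $-1\le\gamma<0$ when the datum is small in a weighted $L^3_{x,v}$ space and has some additional integrability. For $\gamma<-1$ they gave a local theory for large data in $L^{6/(3+\gamma)}_{x,v}$. Its corrected form~\cite[Theorem 1.4]{CHJS26} provides a local solution, unique in a Strichartz class, for every $f_0\in L^1\cap L^{6/(3+\gamma)}$. These results leave open whether uniqueness persists in time for large data, and whether the exponent can be lowered.

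Non-uniqueness for hard spheres was recently proved in~\cite{OAI1,OAI2}. The datum there is singular at the critical scaling, and the solutions separate immediately. For soft potentials, Chen, Shen and Zhang~\cite{CSZ23}, following Chen and Holmer~\cite{CH22}, proved that the solution map is not uniformly continuous in Sobolev spaces of low order. Singularities from smooth data are known for the very hard range $\sqrt3<\gamma\le2$, see~\cite{JSWZZ26} and, for the Landau equation,~\cite{BCG26}. We know of no earlier example in which a solution of~\eqref{E:Cauchy} is unique for a positive time and then ceases to be so.

\subsection{Main results}
A function $f\ge0$ is a \emph{mild solution} if, along almost every line $t\mapsto(x+tv,v)$, the gain and loss terms are locally integrable and~\eqref{E:Cauchy} holds in integral form. We call it \emph{conservative} on $[0,T']$ if in addition $f\in C([0,T'];L^1)$, the entropy inequality holds, and
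\[
\lr v^3f,\quad \lr v^2Q^+(f),\quad \lr v^2fL(f)\ \in L^1([0,T']\times\R^6).
\]
Such a solution satisfies the local conservation laws of mass, momentum and energy.

\begin{thm}\label{result1}
Assume~\eqref{D:kernel}, and let $p<\infty$ and $1<s<6/(3+\gamma)$. There exist a compactly supported $0\le f_0\in L^p(\R^6)$, times $0<T<T'$, and conservative solutions $f^z\in C([0,T'];L^s)$ of~\eqref{E:Cauchy}, indexed by $z\in[0,1]$, with the following properties.
\begin{enumerate}
\item[(i)] Every mild solution with datum $f_0$ and non-increasing mass equals $f^0$ on $[0,T]$.
\item[(ii)] The functions $f^z(T')$ are pairwise distinct.
\item[(iii)] $L(f^z)$ is bounded on $\{|t-T|\ge\ve\}$ for every $\ve>0$.
\end{enumerate}
Each $f^z$ extends to a global DiPerna--Lions solution.
\end{thm}

For $\gamma<-1$ and $p$ large, this datum is covered by the local theory of~\cite{HJ22,CHJS26}. That theory therefore has no global counterpart for large data. Restarting at time $T$ gives the second result.

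\begin{thm}\label{result2}
Assume~\eqref{D:kernel} and let $1<s<6/(3+\gamma)$. There is a datum in $L^1\cap L^s$, with finite energy and entropy, which has a continuum of conservative solutions in $C_tL^s_{x,v}$, no two of which agree on any interval $[0,t]$ with $t>0$.
\end{thm}

For $\gamma\le-1$ this reaches the exponent of the well-posedness results above. The datum in Theorem~\ref{result1} is unbounded, and our method uses this. We make no claim about bounded or smooth data.

The construction uses a sequence of levels, with time scales $T_n$ and velocity scales $V_n\ll T_n$. The datum contains very thin beams of speed one. They are summable in $L^p$, yet they remove any slow particle that they meet. A Besicovitch arrangement of beams removes a prescribed region of phase space and almost nothing else.

Before time $T$, the beams cool a core of gas by evaporation, so that its collision frequency blows up. Each level leaves behind a stack of cold shear layers. After time $T$, each stack multiplies a small population of particles and passes it to the next larger level. At regular intervals we keep only the products of the self-collisions of this population. This quadratic step makes the zero population stable under errors, while a nonzero population can still sustain itself from arbitrarily small scales.

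Several ideas have earlier sources. Thin tubes acting through the loss term drive the ill-posedness in~\cite{CH22,CSZ23}. Branching in finely interleaved cold streams, and the adjustment of a vanishing seed, are taken from~\cite{OAI1,OAI2}. Our filters rest on the Venetian blind construction of Davies~\cite{Dav52}, see also~\cite{Fal86}. Runaway evaporation is familiar in atomic physics~\cite{KvD96}. The recovery of pointwise bounds by iterating Duhamel's formula is in the spirit of~\cite{DHWY17}.

\subsection{Organization of the paper}
Section~\ref{S2} collects estimates for the collision operator. In Section~\ref{S3} we design one level for an ideal equation, in which particles can be deleted at will. In Section~\ref{S4} deletion is replaced by absorption along tubes. In Section~\ref{S5} the absorption is produced by beams, the levels are joined, and the theorems are proved.

\section{Estimates for the collision operator}\label{S2}

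Set $\mu=3+\gamma$, $\kappa=\mu/3$, $q=6/\kappa$ and $\alpha=\min(\kappa/4,|\gamma|)$. We may assume $p\ge s$. Fix $\delta$ and an integer $k$ with
\begin{equation}\label{delta}
0<\delta<\min(\alpha/4,1/p),\qquad k\ge20+10/\delta .
\end{equation}
Let $U(t)h=h(x-tv,v)$ and $WF(t)=\int^tU(t-t')F(t')dt'$. The lower limit will be clear from the context, and all time intervals are bounded. For functions of $v$, and of $(x,v)$, we put
\begin{gather*}
|f|_j=\|\lr v^jf\|_{L^\infty_v},\qquad |f|_*=\|\lr v^4f\|_{L^q_v}\le C|f|_5,\\
\|h\|=\sup_x|h|_k,\qquad [h]=\sup_{t\ge0,\,x}|U(t)h|_*\le C\|h\|.
\end{gather*}
The substitution $v\mapsto x-(t-t')v$ and the local integrability of $|t|^{-3q'/q}$ give
\begin{equation}\label{disp}
\sup_t\,[WF(t)]\le C\big\|\,|F|_4\big\|_{L^q_{t,x}}.
\end{equation}

Carleman's representation reads
\[
Q^+(f,g)(v)=\int_{\R^3}\frac{f(v+\xi)}{|\xi|}\int_{\xi^\perp}g(v+\zeta)\,\mathsf k(|\xi|,|\zeta|)\,d\zeta d\xi,
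\]
where $\mathsf k$ is comparable to $(|\xi|^2+|\zeta|^2)^{(\gamma-1)/2}\le|\xi|^{2\kappa-2}|\zeta|^{\kappa-2}$. Hence, for $f,g\geq0$,
\begin{equation}\label{Carl}
Q^+(f,g)\le C\,If\;\Pi g,
\end{equation}
where $If=|\cdot|^{2\kappa-3}*f$ and $\Pi g(v)=\sup_\xi\int_{\xi^\perp}g(v+\zeta)|\zeta|^{\kappa-2}d\zeta$. Direct integration gives
\begin{equation}\label{Pi}
\Pi\lr\cdot^{-2}\le C,\qquad \Pi|\cdot|^{-\beta}\le C|v|^{\kappa-\beta}\quad(\kappa<\beta<2).
\end{equation}

\begin{lem}
For $f,g\ge0$ and $j\ge5$,
\begin{gather}
L(f)\le C|f|_*,\qquad Q^+(f,g)\le C|f|_*|g|_*,\label{G2}\\
|Q^+(f,g)|_j\le C_j\big(|f|_*|g|_j+|f|_j|g|_*\big).\label{G1}
\end{gather}
\end{lem}
\begin{proof}
H\"older's inequality gives the bound on $L$. It also gives $If\le C\lr v^{2\kappa-3}\|\lr v^4f\|_{L^{r}}$ for $r\in\{q/2,q\}$. By Cauchy--Schwarz,
\[
Q^+(f,g)^2\le Q^+(\lr\cdot^2f^2,\lr\cdot^{-2})\,Q^+(\lr\cdot^2g^2,\lr\cdot^{-2}),
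\]
so~\eqref{Carl} and~\eqref{Pi} yield~\eqref{G2}. One of $v',v'_*$ has modulus at least $|v|/2$. Put that argument in $\Pi$, where it contributes $C\lr v^{\kappa-j}$ times its norm $|\cdot|_j$. Since $3\kappa-3<0$, we get~\eqref{G1}.
\end{proof}

\begin{lem}\label{weak}
Let $f_j(v)\rightharpoonup f(v)$ with $|f_j|_k$ bounded. Then $Q^+(f)$ is continuous, $|Q^+(f_j)-Q^+(f)|_4\to0$, and $L(f_j)\to L(f)$ uniformly.
\end{lem}
\begin{proof}
If $v_j\to v$, then $f_j(v_j+\cdot)\rightharpoonup f(v+\cdot)$. In Carleman's formula, small and large values of $|\xi|$ or $|\zeta|$ contribute uniformly little. In polar coordinates the rest is a bilinear form on $L^2$, given by the tensor product of a Hilbert--Schmidt operator in the radii and the Funk transform on $L^2(S^2)$. Both are compact, so $Q^+(f_j)(v_j)\to Q^+(f)(v)$. Large $v$ are controlled by~\eqref{G1}. The claim for the convolution $L$ is elementary.
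\end{proof}

The next lemma is a form of the weak-strong uniqueness principle of~\cite{Lio94}.

\begin{lem}\label{WS}
Let $f\in L^\infty_tL^1_{x,v}$ be a mild solution with $L(f)$ bounded. A mild solution $\tilde f$ with the same datum and non-increasing mass equals $f$.
\end{lem}
\begin{proof}
The function $w=(f-\tilde f)_+$ satisfies $Dw\le2Q^+(f,w)+fL((\tilde f-f)_+)$. Since $f$ conserves mass, $\|(\tilde f-f)_+\|_{L^1}\le\|w\|_{L^1}$. Thus $\|w(t)\|_{L^1}\le3\|L(f)\|_\infty\int_0^t\|w\|_{L^1}$, and both parts of $f-\tilde f$ vanish.
\end{proof}

\section{The Boltzmann equation with a mask}\label{S3}

A \emph{mask} is the interior $O$ of a closed semialgebraic subset of $\R\times\R^6$. A function $g\ge0$ with $\|g\|$ bounded is a \emph{solution with mask $O$} if
\begin{equation}\label{mask}
g=0\ \text{outside }O,\qquad Dg=Q(g)\ \text{in }O,\qquad Dg\le Q^+(g)\ \text{everywhere}.
\end{equation}
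Almost every line crosses $\partial O$ transversally and finitely often. So~\eqref{mask} says that particles outside $O$ are deleted, and that $g$ restarts from zero when a line enters $O$. By~\eqref{G1}, Picard iteration gives local existence, uniqueness, and Lipschitz dependence on the datum in $\|\cdot\|$. We write $B_r=\{|v|<r\}$.

\subsection{Two homogeneous solutions}

\begin{lem}\label{layer}
For any $\rho,\sigma,\ve>0$ there is a bounded solution $G_0(t,v)$ on $[-1,1]$ with mask $B_\sigma$ and $|\int G_0\,dv-\rho|\le\ve$.
\end{lem}
\begin{proof}
Let $\sM$ be the standard Maxwellian, and let $G$ have mask $B_H$ and datum $\sM1_{B_H}$. Rescaling to radius $\sigma$ and density $\rho$ turns a time interval of length $2$ into one of length $2\rho(H/\sigma)^{|\gamma|}$. It therefore suffices to prove $|G-\sM|\le e^{-cH^2}$ for $t\le H^3$ when $H$ is large.

Put $\Phi=1_{B_H}\log(G/\sM)$ and $\tilde G=\sM e^\Phi=G+\sM1_{B_H^c}$. As long as $G\le1$, the inequality $y\le e^y-1$ gives
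\begin{align*}
\frac d{dt}\int_{B_H}(G\Phi-G+\sM)&=\frac12\iiint BGG_*(\Phi'+\Phi'_*-\Phi-\Phi_*)\\
&\le\frac12\iiint B(\tilde G\tilde G_*-GG_*)\le Ce^{-H^2/4}.
\end{align*}
The entropy on the left controls $\int_{B_H}(\sqrt G-\sqrt\sM)^2$. Hence $|G-\sM|_*\le e^{-cH^2}$ for $t\le H^3$. By~\eqref{G2}, $(\partial_t+L(G))(G-\sM)=O(e^{-cH^2})$ on $B_H$. This proves the claim, with a smaller $c$, and keeps $G<1$.
\end{proof}

We use the following consequence of the global existence and decay theorems of~\cite{DHWY17} on the torus, applied to data independent of $x$. Let $G(0)\geq0$ have the mass, momentum and energy of $\sM$, and let $|\sM^{-1/2}(G(0)-\sM)|_j$ be small for a suitable large $j$. Then the homogeneous solution is global, this norm stays bounded, and $G(t)\to\sM$ uniformly.

\begin{lem}\label{cool}
There is $c>0$ with the following property for all small $\theta>0$. There is a bounded homogeneous solution $G$ on some interval $[0,t_1]$, whose mask is a ball with piecewise constant radius, first $B_3$ and last $B_{10\theta}$, such that
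\[
G(0)\le1,\qquad \mathsf a\le G(t_1)\le2\mathsf a\ \text{ on }B_{10\theta},\qquad \mathsf a\ge c\,\theta^{-\mu-|\gamma|/2}.
\]
\end{lem}
\begin{proof}
From a centered Maxwellian with density $\rho$ and temperature $\Theta$, remove the particles with $|v|>H\sqrt\Theta$. The fraction of energy removed is at least $H^2/3$ times the fraction of mass removed. Fix $H$ large. By the result just quoted, the remainder relaxes to a new Maxwellian. For it $\rho\Theta^{\gamma/4}$ is strictly larger, and $\Theta$ is smaller by a fixed factor in $(1/2,1)$. The same holds, with a nearby factor, for radial functions uniformly close to the first Maxwellian.

Start with $H\sqrt\Theta=3$ and amplitude one. Repeat this step, waiting long enough each time, until $20\theta\le\sqrt\Theta\le40\theta$. Then $\rho\ge c\theta^{|\gamma|/2}$. The amplitude is at least $c\theta^{|\gamma|/2-3}$, and it varies by a factor at most $e^{1/8}$ on $B_{10\theta}$. Cut once more, to this ball.

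Finally, replace the finitely many instantaneous cuts by masks on short time intervals, and use a large ball as the mask between them. This changes the final state arbitrarily little.
\end{proof}

\subsection{A test function}
For a function $\Psi(v)$ put
\[
\cA\Psi(v,u)=\int B\,[\Psi(v')+\Psi(u')-\Psi(v)-\Psi(u)]\,d\omega,
\]
where $u$ plays the role of $v_*$. Given $R$ and $\nu$, let
\[
\Gamma=\{|v|<R,\ |v_1|>\nu\},\qquad\psi=\min(|v_1|,1)1_\Gamma.
\]

\begin{lem}\label{test}
There exist $R\ge10$, $\nu\in(0,\frac1{10})$, and points $u^1,\dots,u^{n_*}$ of the annulus $\{u_1=0,\ 1\le|u|\le2\}$ with the following property. For $v\in\Gamma$, $|u|\le3$ and $|u_1|\le\nu/2$ we have $\cA\psi\ge\mathsf q$, where $\mathsf q(v,u)$ is bounded, uniformly Lipschitz in $u$, and
\[
\bar{\mathsf q}(v):=\frac1{n_*}\sum_i\mathsf q(v,u^i)\ge c>0\quad\text{on }\Gamma.
\]
\end{lem}
\begin{proof}
The law of $v'$ is comparable to the uniform law on the sphere with diameter $[u,v]$. Put $w=v-u$. Then $y=v_1'-u_1$ has a law comparable to the uniform law on $[(w_1-|w|)/2,(w_1+|w|)/2]$, and $u_1'-u_1=w_1-y$.

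The function $\psi_0=\min(|\cdot|,1)$ is subadditive, so $\psi_0(y)+\psi_0(w_1-y)-\psi_0(w_1)\ge0$. If $|(w_2,w_3)|\ge1/2$, the mean of this quantity is at least $c$. Indeed, for $|w_1|\le3$, with probability at least $c$ we have $yw_1<0$ and $|y|\ge c$. For $|w_1|>3$, with probability at least $c$ both $|y|$ and $|w_1-y|$ exceed $1$.

The shift by $u_1$ and the restriction to $|v_1|>\nu$ cost at most $C\nu$. An outgoing particle can leave $B_R$ only if $|v|>R/2$. It does so with probability $O(R^{-2})$, because its squared speed is spread over an interval of length $|v+u||v-u|$ which ends below $R^2+9$. So we may take
\[
\mathsf q=|w|^\gamma\big(c\,\varphi(|(w_2,w_3)|)-CR^{-2}1_{|v|>R/2}-C\nu\big),
\]
with $\varphi$ Lipschitz and $1_{[1,\infty)}\le\varphi\le1_{[1/2,\infty)}$.

Integrate in $u$ over the annulus. For $R$ large, the first two terms give at least $c\lr v^\gamma$. The last term gives $O(\nu\int_0^4(\nu^2+r^2)^{\gamma/2}r\,dr)$, which tends to zero with $\nu$ because $\gamma>-3$. Fix $\nu$ small, and replace the integral by a fine equidistributed sum.
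\end{proof}

\subsection{The mask of one level}\label{onelevel}
Put $K=2R+10$ and $\tau=\nu/(1000K)$. Let $\theta$ be small, depending on the constants so far, and set
\begin{gather*}
d=K\tau\theta,\qquad\rho=\theta^{-1/2},\qquad\sigma=\theta^2,\\
\cS h(x,v)=\tau^{-1}\theta^{-\mu}h\Big(\frac x{\tau\theta},\frac v\theta\Big).
\end{gather*}
The map $f\mapsto\cS f(t/\tau)$ preserves the Boltzmann equation. The mask $O$ lives on a time interval $[-t_0,1]$ with $t_0<1$. It is the interior of the closure of the union of three parts.

\emph{The layers.} For $t<1/4$ let $\cC$ be the union, over integers $j$ with $|10j+5|d\le R+3$, of the sets
\[
|x_1-(10j+5)d|<2d-2\sigma(t+1),\quad |x_2|,|x_3|<R+8-3(t+1),\quad |v-u^j|<\sigma.
\]
The index of $u^j$ is taken modulo $n_*$. On the $j$th set let $\mathsf c=G_0(t,v-u^j)$, with $G_0$ from Lemma~\ref{layer} for $\ve=\theta$. Let $\mathsf c=0$ elsewhere. The layers are disjoint in space and no line enters them, so $\mathsf c$ is a solution with mask $\cC$. It vanishes for $|x_1|\le3d$.

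\emph{The core.} Prolong the velocity mask of Lemma~\ref{cool} by six periods $P_0,\dots,P_5$, each of length $s_0/(\mathsf a\theta^\mu)$, on which it equals respectively
\[
B_{10\theta},\quad B_{20\theta},\quad\{11\theta<|v|<12\theta\},\quad B_{20\theta},\quad B_{10\theta},\quad\R^3 .
\]
Here $s_0$ is a small constant. Let $t_2$ be the end of $P_5$, and let $\bar r$ be the largest speed allowed before $P_5$. Choose $A_*\ge\sup G_0$ so large that $t_0=t_2/((1-\tau)A_*)$ satisfies $20\bar rt_0<\tau\theta$.

We use the accelerated solution $A_*G(A_*(t+t_0),v)$, so that $P_5$ ends at $t=-\tau t_0$. Let $\Omega=\{|x|_\infty<(K-1)\tau\theta\}$. The spatial factor of the mask is the cube
\[
|x|_\infty<(K-1)\tau\theta-2\bar r(t+t_0)
\]
before $P_5$, and it is $\Omega$ during $P_5$.

\emph{The signal region.} For $t>\tau$ and $|x|_\infty<K-1$, the allowed velocities are
\[
B_{\nu/4}\ \text{ until }\tau+\theta,\qquad B_{\nu/4}\cup\Gamma\ \text{ until }\tfrac14,\qquad\Gamma\ \text{ until }\tfrac12 .
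\]
There are two ways to finish. A \emph{linear} level keeps $\Gamma$ until $t=1$. A \emph{quadratic} level allows $B_{2R}$ until $t=3/4$, and then $\{R+1<|v|<2R,\ |v_1|>\nu\}$.

\smallskip
Let $\bar g$ be the solution with mask $O$ on $[-t_0,\tau)$ with datum
\[
\bar g_0=\mathsf c(-t_0)+A_*G(0)1_\Omega\le A_*.
\]
It equals $\mathsf c$ outside $\Omega$. Before $P_5$ it equals the homogeneous solution on the shrinking cube. By scaling and~\eqref{G1}, for $s_0$ small,
\begin{equation}\label{coreup}
\bar g\le\hat g:=CA_*\mathsf a\lr{v/\theta}^{-k}\quad\text{in }\Omega\text{ during }P_0,\dots,P_5 .
\end{equation}
Carleman's formula shows that $Q^+(1_{B_r})>0$ on $B_{\sqrt2r}$, and that the gain term of the shell used in $P_2$ is positive on $\overline{B_{10\theta}}$. Therefore
\begin{equation}\label{corelow}
\bar g\ge cA_*\mathsf a\quad\text{for }|x|_\infty\le(K-\tfrac54)\tau\theta,\ v\in B_{10\theta},\text{ during }P_5 .
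\end{equation}
The constants in~\eqref{coreup} and~\eqref{corelow} do not depend on $\theta$ or $A_*$.

\subsection{Amplification}
Define
\[
\Sigma=\{|x|_\infty\le K-2,\ |v|\le2R,\ |v_1|\ge\nu\},\qquad m(h)=\int_\Sigma h .
\]
A \emph{signal} is a function $h\ge0$ supported in $|x|_\infty\le K$.

\begin{prop}\label{amp}
If $\theta$ is small, there is $\ve_0>0$ with the following property. For a signal with $\|h\|\le\ve_0$, the solution $\bar g$ with mask $O$ and datum $\mathsf c(\tau)+\cS h$ exists on $[\tau,1]$ and satisfies $\|\bar g-\mathsf c\|\le1$. The function $\bar g(1)$ is supported in $\Sigma$. At a linear level $m(\bar g(1))\ge2m(h)$. At a quadratic level $m(\bar g(1))>0$ if $m(h)>0$.
\end{prop}
\begin{proof}
The function $Q^+(\mathsf c)$ vanishes on $B_{\nu/4}\cup\Gamma$, so $\mathsf c$ is the solution for $h=0$. Gronwall's inequality gives $\|\bar g-\mathsf c\|\le C_\theta\ve_0$. We choose $\ve_0$ after $\theta$, so that $C_\theta\ve_0$ is as small as needed. By finite speed of propagation, $\bar g-\mathsf c$ is supported in $|x|\le R+1$ for $t\le1/2$, and in $|x|\le2R+1$ afterwards.

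For $\tau+\theta<t<1/4$ and $v\in\Gamma$ put $\mathsf p(t,x,v)=\int\mathsf c(t,x,u)\mathsf q(v,u)du$. In this formula we extend the stack to all $j\in\mathbb Z$ and all $x_2,x_3$, which changes nothing for $|x|\le R+1$. Let
\[
\chi=W\big(\tfrac25\rho\bar{\mathsf q}-\mathsf p\big).
\]
A line with $v\in\Gamma$ crosses one period of the stack in time $O(d)$, and the layers fill a fraction $\frac25+O(\sigma/d)$ of the period. Hence
\[
|\chi|\le C(\rho d+\rho\sigma/d+\theta)\le C\theta^{1/2}.
\]
So $\Psi=(\psi+\chi)1_\Gamma$ satisfies, for $v\in\Gamma$ and $|x|\le R+1$,
\[
\nu/2\le\Psi\le2,\qquad D\Psi+\int\mathsf c(u)\cA\Psi(v,u)du\ge\tfrac25\rho\bar{\mathsf q}-C\rho\theta^{1/2}\ge c\rho .
\]

We use $\int Q(\bar g)\Psi\,dv=\frac12\iint\bar g(v)\bar g(u)\cA\Psi$. Pairs with no velocity in $\Gamma$ contribute non-negatively. A collision between a layer particle and a particle in $B_{\nu/4}$ produces $\Psi\ge c$ with probability at least $c$. Let $\mathsf n(t)$ be the rate of such collisions. Then
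\[
\frac d{dt}\int\bar g\Psi\ge(c\rho-C_\theta\ve_0)\int\bar g\Psi+c\,\mathsf n(t).
\]

The particles of $\cS(h1_\Sigma)$ have total mass $\tau^2\theta^{6-\mu}m(h)$. They start in $|x_1|\le d$, with $|v|\le2R\theta$ and $|v_1|\ge\nu\theta$. They reach no layer before time $\tau+\theta$, and their lines advance at least $100d$ in $x_1$ by time $1/8$. These lines therefore spend a time at least $c$ in the layers, where the collision rate is at least $c\rho$. So at least half of this mass is counted in $\int_{\tau+\theta}^{1/8}\mathsf n$. For $\theta$ small it follows that
\[
\int_{v\in\Gamma}\bar g(\tfrac14)\ge c\,e^{c\theta^{-1/2}}\tau^2\theta^{6}m(h)\ge4m(h).
\]
After $t=1/4$ the collision frequency is at most $C_\theta\ve_0$. This proves the linear case.

At a quadratic level we have $\bar g(1/2)\ne0$. On $(1/2,3/4)$, $\bar g\ge c\tilde g$ with $\tilde g=1_{B_{2R}}WQ^+(\bar g)\ne0$. By~\eqref{disp} and approximation, $(t,x)\mapsto\tilde g(t,x,\cdot)$ is continuous in $|\cdot|_*$. So $Q^+(\tilde g)$ is continuous, and it is positive somewhere in the mask. Hence $\bar g$ has a positive lower bound on some open set. Since $Q^+(1_{B_r})>0$ on $B_{\sqrt2r}$, positivity spreads to any velocity of $B_{2R}$ in an arbitrarily short time. Thus $m(\bar g(1))>0$.
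\end{proof}

\section{The Boltzmann equation with absorption}\label{S4}

\subsection{Screens}
A \emph{tube} is a set $\{(t,x):(t,x-(x\cdot e)e)\in F\}$, where $e\perp e_1$ is a unit vector and $F\subset\R\times e^\perp$ is compact. A \emph{screen} is a finite union of tubes. In the next lemma, lines are identified with their state $(x,v)$ at time $t_1$.

\begin{lem}\label{screen}
Let $Z\subset\R^6$ be a closed box, let $Z'\supset Z$ be bounded, and let $\ve>0$. There is a screen with the following properties.
\begin{enumerate}
\item[(i)] It lies in $\{t_1<t<t_1+\ve\}$, and its $x_1$-range is within $\ve$ of that of $Z$.
\item[(ii)] Every line of $Z$ meets its interior.
\item[(iii)] The lines of $Z'\setminus Z$ which meet it have measure less than $\ve$.
\end{enumerate}
\end{lem}
\begin{proof}
All speeds are bounded by some $H$. Slightly enlarging a compact set changes the measure of the lines which meet it arbitrarily little, and we use this freely.

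\emph{Step 1: one space dimension.} Let $J$ and $\mathcal I$ be compact intervals. We construct a finite union of segments in the $(t,y)$-plane, close to $\{t_1\}\times J$, which meets all lines of $J\times\mathcal I$ and only a set of small measure of other lines.

To a vector $(\Delta t,\Delta y)$ attach the affine function $\phi(w)=\Delta y-w\Delta t$. The lines of slope $w$ which meet a segment with this vector form an interval of length $|\phi(w)|$. Suppose $0<\phi\le\tilde\phi$ on $\mathcal I$. Join the ends of the segment by a zigzag whose pieces alternate between $\tilde\phi/n$ and $(\phi-\tilde\phi)/n$. For $w\in\mathcal I$ the function $y-wt$ does not increase along pieces of the second kind. So every line of slope $w$ which meets the segment meets a piece of the first kind. Keep only these pieces. For $n$ large they are as close to the segment as we wish.

Start from $\{t_1\}\times J$ and iterate along a finite sequence $|J|=\phi_0\le\phi_1\le\cdots$ on $\mathcal I$, where $\phi_i$ is the sum over generation $i$. Take each generation very close to the preceding one. Then, for $|w|\le H$, the lines of slope $w$ which meet the last generation have measure at most $\min_i|\phi_i(w)|+\ve'$.

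We first take $\phi_i=\lambda(w-z_i)$, with $z_i$ decreasing in small steps from $\min\mathcal I-\ve'$ to $-H$. We then take $\phi_i=\lambda'(z_i-w)$, with $z_i$ increasing in small steps from $\max\mathcal I+\ve'$ to $H$. For $\lambda'\gg\lambda\gg1$ the sequence increases on $\mathcal I$. For small enough steps, $\min_i|\phi_i(w)|\le\ve'$ whenever $\operatorname{dist}(w,\mathcal I)\ge\ve'$. This proves the claim.

\emph{Step 2: three dimensions.} Let $B$ be the spatial side of $Z$. The set $\{t_1\}\times B$ meets exactly the lines with $x\in B$. Suppose that a finite union of boxes $\{t_j\}\times B_j$ is given. Replace the $i$th side of each by the set of Step 1 for the $i$th velocity interval of $Z$, and enlarge the other two sides slightly. This imposes the constraint on $v_i$, up to small measure, and loses no line of $Z$. The resulting compact set can again be replaced by finitely many nearby boxes at fixed times, which meet all the lines that it met. Do this for $i=1,2,3$.

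\emph{Step 3: tubes.} The pairs $(y,w)$ whose line passes through a given point form a straight line in the $(y,w)$-plane. So Step 1 also shows that a rectangle can be covered by finitely many strips whose union has arbitrarily small additional area in a given bounded set. Apply this in the $(x_2,x_3)$-plane to each $B_j$, multiply by the $x_1$-side, and thicken slightly. We obtain a screen. To place it in $\{t>t_1\}$, begin Step 2 slightly later with a slightly larger box.
\end{proof}

\subsection{The absorption problem for one level}
A level occupies the region
\[
\cR=\{-t_0\le t\le1,\ |x|_\infty<K\}\setminus\{-\tau t_0<t<\tau,\ |x_1|<d\}.
\]
The hole will contain the next level. Given a small $\eta>0$, we choose three kinds of absorbers.

\emph{Walls.} The outer wall is $\{|x|_\infty\ge K-1\}$. The inner wall is $\{|x_1|\le2d,\ x\notin\Omega\}$ for $-t_0+2\eta\le t\le\tau$. The parts of these sets with $|x|_\infty\le K$ are covered by finitely many tubes contained in them and in $\{|x_1|\le K\}$.

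\emph{Fixed screens.} Take equally spaced times in $(-t_0+\eta,1)$ with gaps less than $\eta$. At each of them, consider the points with $(t,x)\in\cR$ and $|v|\le1/\eta$ which lie outside the walls and at distance at least $\eta$ from $O$. Cover them by boxes of diameter less than $\eta/2$, each containing such a point, and apply Lemma~\ref{screen} to each box. We make these screens so accurate that they end before $t=1$, and that the other lines with $|x|,|v|\le1/\eta$ which they meet have total measure less than $\eta$. The fixed screens chosen between the beginning of $P_5$ and time $\tau$ stay in $|x_1|>3d/2$.

\emph{Adjustable screens.} Tile $\{|x|_\infty\le K-2,\ |v|_\infty\le3\}$ by boxes $Z_i$ of diameter less than $\eta$. For each, take a screen in $\{-t_0<t<-t_0+\eta\}$ from Lemma~\ref{screen}. We require that all the other adjustable screens together meet less than a fraction $\eta$ of $Z_i$. The $i$th screen has an intensity $\lambda_i\in[0,1]$.

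\smallskip
Fix neighborhoods of all these sets, so thin that they have the same properties and shrink as $\eta\to0$. We consider
\begin{equation}\label{abs}
Dg+ag=Q(g)+F\quad\text{in }\cR,\qquad g(-t_0)=g_0,
\end{equation}
with zero inflow on the lateral boundary, and with $g(\tau)=\cS h$ on $\{|x_1|<d\}$ for a signal $h$. The number $\Lambda$ below is large depending on $\eta$. We assume:
\begin{enumerate}
\item[(A1)] $0\le F\le\eta|g|_{20}\lr v^{-k}$, and $a(t,x,v)\ge0$.
\item[(A2)] For $|v|\le\Lambda^{1/2}$ we have $a\ge\Lambda$ on the walls, on the fixed screens, and on the adjustable screens with $\lambda_i=1$.
\item[(A3)] We have $a\le\eta$ outside the neighborhoods of the walls, of the fixed screens, and of the adjustable screens with $\lambda_i>0$.
\end{enumerate}
The datum will satisfy, for a constant $C_*$,
\begin{equation}\label{good}
\begin{gathered}
\|g_0\|\le C_*,\qquad g_0=0\ \text{ for }|x|_\infty>K-\tfrac12,\\
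g_0\ge A_*\ \text{ for }|x|_\infty\le K-2,\ |v|\le3 .
\end{gathered}
\end{equation}
Put
\[
\phi_i=\frac1{|Z_i|}\int_{Z_i}\big(U(-\eta)g(-t_0+\eta)-\bar g_0\big).
\]
Collisions change $g$ by $O(\eta)$ during this short time, and $g_0\ge\bar g_0$. So for $\eta$ small
\begin{equation}\label{sign}
\lambda_i=0\ \Longrightarrow\ \phi_i\ge-\sqrt\eta,\qquad\lambda_i=1\ \Longrightarrow\ \phi_i\le\sqrt\eta .
\end{equation}
We say that the level is \emph{tuned} if $|\phi_i|<2\sqrt\eta$ for all $i$. This condition is void for solutions which stop before $-t_0+\eta$.

\begin{prop}\label{level}
If $\theta$ is small, there are constants $C_*,C^*,E$ such that the following holds for every $\ve>0$ and all sufficiently small $\eta$. Let $g$ be a tuned solution of~\eqref{abs} on $[-t_0,t']$ with $\|g\|\le2C^*$. Assume {\rm(A1)--(A3)}, \eqref{good} and $\|h\|\le\ve_0$. Write $h'=g(1)$ if $t'=1$. Then, whenever the quantities are defined:
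\begin{enumerate}
\item[(a)] $\|g\|\le C^*$.
\item[(b)] The restriction of $\cS^{-1}g(-\tau t_0)$ to $|x|_\infty\le K-\frac12$ satisfies~\eqref{good}.
\item[(c)] $\|h'\|\le E[h]+\ve$, \ $[h']\le E\|h\|_{L^1}^{1/q}+\ve$, \ and $\|h'\|_{L^1}\le m(h')+\ve$.
\item[(d)] At a linear level, $m(h')\ge2m(h)-\ve$. At a quadratic level, $\|h'\|\le E[h]^2+\ve$.
\end{enumerate}
Moreover, for every $m_0>0$ there is $m_1>0$ such that, for $\eta$ small:
\begin{enumerate}
\item[(e)] At a quadratic level, $m(h)\ge m_0$ implies $m(h')\ge m_1$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to consider solutions $g_j$ with $\eta_j\to0$, and to prove the claims along a subsequence. We extend $g_j$ by zero. Terms $o(1)$ may depend on $C^*$. The constant $C_*$ is fixed in Step 4, independently of $C^*$, and $C^*$ is then given by Step 3.

\emph{Step 1: decay outside the mask.} Consider times bounded away from $-t_0$ and $\tau$. A line spends a time $O(1/|v|)$ in $\cR$, so by~\eqref{G1}
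\begin{equation}\label{fast}
\lr v^kg_j\le C(C^*)/|v|\quad\text{for large }|v|.
\end{equation}
Suppose that a line of bounded speed stays at a positive distance from $O$ during a short fixed time interval. For $j$ large it is absorbed in that interval by a fixed screen or a wall. After that it gains at most $C(C^*)$ times the length of the interval. Hence
\begin{equation}\label{off}
\lr v^kg_j\to0\quad\text{uniformly at any positive distance from }O .
\end{equation}

\emph{Step 2: the limit.} By mass balance $Dg_j$ is bounded in $L^1(\cR\times\R^3)$. Also $g_j$ is bounded in $L^\infty$. The averaging lemma~\cite{GSR02} states that the velocity averages of such a sequence are compact in $L^1_{\rm loc}$. So we may assume that $g_j(t,x,\cdot)\rightharpoonup\bar g(t,x,\cdot)$ for almost every $(t,x)$. Lemma~\ref{weak} gives $Q(g_j)\rightharpoonup Q(\bar g)$ and
\begin{equation}\label{strong}
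\big\|\,|Q^+(g_j)-Q^+(\bar g)|_4\big\|_{L^q_{t,x}}\to0 .
\end{equation}

On a compact family of line segments in $O$, we have $a_j\le\eta_j$ except on a set of lines of measure $o(1)$. With~\eqref{off}, this shows that $\bar g$ is a solution with mask $O$. Since $g_j$ is tuned, the datum is $\bar g_0$. Thus, before time $\tau$, $\bar g$ is the solution of Subsection~\ref{onelevel}.

Let $h_j\rightharpoonup h$. The neighborhood of the inner wall does not meet the rescaled copy of $\Sigma$. So after time $\tau$, $\bar g$ is the solution of Proposition~\ref{amp} for a signal between $h1_\Sigma$ and $h$. In particular $\|\bar g\|$ is bounded independently of $C_*$ and $C^*$. Proposition~\ref{amp} now gives the last claim of (c), the first claim of (d), and (e).

\emph{Step 3: proof of} (a). Discard the absorption and the loss term. By~\eqref{disp} and~\eqref{strong}, $\sup_{t,x}|g_j|_*\le C(C_*+1)+o(1)$, with $C$ independent of $C^*$. Then~\eqref{G1} is a linear inequality for $\|g_j\|$. Gronwall's lemma bounds $\|g_j\|$ by a constant depending only on $C_*$. We call it $C^*$.

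\emph{Step 4: proof of} (b). We work in the slab $|x_1|<2d$. The constants $c,C$ in this step do not depend on $\theta$, $A_*$, $C_*$ or $C^*$. We denote by $e_j$ functions with $\sup_{t,x}|e_j|_*\to0$.

The velocity masks of $P_0$ and $P_2$ have disjoint closures, and the faces of the slab are away from $O$. By~\eqref{off}, each line in the slab at a time after the middle of $P_2$ has been reset to $o(1)$ since the middle of $P_0$. By~\eqref{coreup}, \eqref{disp} and~\eqref{strong}, from then on $g_j\le C\hat g+e_j$. By~\eqref{G2},
\begin{equation}\label{reset}
L(g_j)\le CA_*\mathsf a\theta^\mu,\qquad Q^+(g_j)\le CQ^+(\hat g)+o(1)\quad\text{uniformly}.
\end{equation}

The masks of $P_2$ and $P_4$ also have disjoint closures, so each line is reset again while~\eqref{reset} holds. Thus $g_j\le C\hat g+o(1)$ during $P_5$. With~\eqref{fast} we obtain $|g_j|_k\le C|\hat g|_k+1$. We take for $C_*$ the resulting bound on $\|\cS^{-1}g_j\|$, increased so that $C_*\ge4^kA_*$.

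During $P_5$ no screen acts inside $\Omega$, apart from an initial time $o(1)$. By~\eqref{reset} we therefore have $g_j\ge cWQ^+(g_j)$ for $|v|\le10\theta$, away from $\partial\Omega$. By~\eqref{corelow}, \eqref{disp} and~\eqref{strong},
\[
g_j\ge cA_*\mathsf a1_{B_{10\theta}}-e_j
\]
for $|x|_\infty\le(K-\frac32)\tau\theta$ in the second half of $P_5$. Insert this into the same inequality and use~\eqref{G2}. We get the pointwise bound $g_j(-\tau t_0)\ge cA_*\mathsf a$ for $|x|_\infty\le(K-2)\tau\theta$ and $|v|\le3\theta$. After applying $\cS^{-1}$, the lower bound is $c\tau\theta^{-|\gamma|/2}A_*$. This exceeds $A_*$ for $\theta$ small.

\emph{Step 5: upper bounds for the signal.} Now $E$ may depend on $C^*$. For $\tau<t<1/2$ let $g^s_j=g_j1_{v\in\mathcal V}$, where
\[
\mathcal V=B_{2R}\cap\big(B_{1/2}\cup\{|v_1|>\nu/2\}\big).
\]
Let $g_j^c$ be the restriction of $g_j$ to the $\sigma$-neighborhood of $\cC$. By~\eqref{off}, $\|g_j-g^s_j-g^c_j\|\to0$ for each such $t$, and $g_j^s$ is $o(1)$ just before $\tau$. The function $Q^+(g_j^c)$ vanishes on $\mathcal V$. Hence
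\[
g_j^s\le U(t-\tau)\cS h_j+1_{\mathcal V}\big(2WQ^+(g_j,g_j^s)+o(1)\big).
\]
By~\eqref{G2}, the boundedness of $L(g_j)$, and Gronwall's lemma,
\[
\sup_x|g_j^s|_*\le E[h_j]+o(1),\qquad\|g_j^s\|_{L^1}\le E\|h_j\|_{L^1}+o(1).
\]

The velocity masks on $(\tau,\tau+\theta)$ and on $(1/4,1/2)$ have disjoint closures. So the term $U(t-\tau)\cS h_j$ has been absorbed by time $3/8$. At that time, \eqref{G2} and~\eqref{disp} give
\[
\|g_j\|\le E[h_j]+o(1),\quad[g_j]\le E\|h_j\|_{L^1}^{1/q}+o(1),\quad\|g_j\|_{L^1}\le E\|h_j\|_{L^1}+o(1).
\]
These bounds persist up to $t=1$, by $Dg_j\le Q^+(g_j)+F_j$, \eqref{G1} and~\eqref{disp}. This proves (c).

At a quadratic level, \eqref{off} applies to $|v|\ge R+\frac12$ at time $3/8$, and to $|v|\le R+\frac12$ at time $1$. Hence $\|h_j'\|\le\int_{3/8}^1\|Q^+(g_j)\|dt+o(1)\le E[h_j]^2+o(1)$.
\end{proof}

\begin{lem}\label{wall}
Assume {\rm(A1), (A2)}, \eqref{good} and $\|g\|\le2C^*$. Then $|g|_{20}\le C\Lambda^{-(k-20)/2}$ on the lateral boundary of $\cR$. The same bound holds at $t=-\tau t_0$ on $\{|x_1|\le d,\ |x|_\infty\ge(K-\frac12)\tau\theta\}$.
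\end{lem}
\begin{proof}
For $0\le j\le k$, let $b_j$ be the supremum of $|g|_{20}$ over the points of $\cR$ which precede one of these points and lie within $c(k-j)$ of it in space and in time. For $c$ small, all such points are in the walls, and $g_0$ vanishes there.

Speeds above $\Lambda^{1/2}$ contribute at most $C\Lambda^{-(k-20)/2}$. For the others, follow the line backwards for the time $c\Lambda^{-1/2}$, or until it leaves $\cR$, and use~\eqref{G1}. This gives
\[
b_{j+1}\le C\Lambda^{-1}b_j+Ce^{-c\Lambda^{1/2}}+C\Lambda^{-(k-20)/2}.
\]
Iterating $k$ times proves the claim.
\end{proof}

\subsection{The remaining parameters}\label{param}
Put $\ve_1=\ve_0/(2E)$. Call a signal \emph{admissible} if
\[
\|h\|\le\ve_0,\qquad[h]\le\ve_1,\qquad\|h\|_{L^1}\le m(h)+m_0 .
\]
Here $m_0$ is so small that $E(2m_0)^{1/q}\le\ve_1/2$ and that $h^0=m_0|\Sigma|^{-1}1_\Sigma$ is admissible. Take $m_1\le m_0$ from (e), and $J$ with $(3/2)^Jm_1>m_0$. We will use one quadratic level for every $J$ linear ones. By (c) and (d), we can fix $\ve\le m_1/2$, and then $\eta$, so that the following hold.
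\begin{enumerate}
\item[(S1)] If $h$ is admissible and $m(h)\le m_0$, then $h'$ is admissible.
\item[(S2)] Along any chain of levels which starts from $h=0$, we always have $m\le m_0/2$.
\end{enumerate}
For (S2), note that at most $J$ linear levels turn the bound $\|h\|\le2\ve$ into $\|h\|\le C_J\ve$. A quadratic level brings this back to $C(C_J\ve)^2+\ve\le2\ve$.

\section{Return to the Boltzmann equation}\label{S5}

\subsection{The beams}
We move the singular time to $t=0$. For $n\ge n_0$, where $n_0$ is large and chosen last, put
\begin{gather*}
T_n=\tau^n,\qquad V_n=\theta^n,\qquad X_n=T_nV_n,\qquad A_n=T_n^{-1}V_n^{-\mu},\\
\Lambda_n=V_n^{-\delta},\qquad H_n=V_n^{-2\delta}.
\end{gather*}
We may assume that $\theta$ was chosen with $\theta^{\delta/2}\le\tau$ and $\tau^{3-s}\theta^{6-s\mu}<1$. From now on, constants may depend on everything except $n$ and $n_0$.

The \emph{normalized variables} of level $n$ are $t/T_n$, $x/X_n$, $v/V_n$ and $f/A_n$. Let $\cR_n$ be the region which equals $\cR$ in these variables. Then $\cR_{n+1}$ lies in the hole of $\cR_n$. Level $n$ is quadratic if $n\equiv n_0+J\pmod{J+1}$, and linear otherwise.

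Let $\varrho>0$ be small. To each tube $(F,e)$ of the walls and screens of level $n$ we attach a set of lines. These are the lines with physical velocity $|v-e|<\varrho$ which cross the plane $x\cdot e=0$ within normalized distance $\varrho^{1/2}$ of $F$. The \emph{beam} of the tube is $H_n$ times the indicator function of this set. Beams of adjustable screens are multiplied by their intensities $\lambda_{n,i}$. Let $\ell^\lambda$ be the sum of all beams. Let $\bar\ell_n$ be the sum of those of level $n$ at full intensity, and let $\bar\ell=\sum\bar\ell_n$. These functions solve the free transport equation. We record three properties.

First, $\bar\ell_n\le CH_n$, and its support has measure at most $CX_n^2$. By~\eqref{delta}, $\bar\ell\in L^p$. Its support is bounded for bounded times.

Second, each line of $\bar\ell_n$ passes within $CX_n$ of the origin, at a time $O(T_n)$. So the velocities present at $(t,x)$ have measure at most $C\min(1,X_n/|x|)^2$, and
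\begin{equation}\label{thin}
L(\bar\ell_n)+\lr v^{3-2\kappa}I\bar\ell_n\le CH_n\min(1,X_n/|x|)^\alpha .
\end{equation}
Note that $\sum H_n^2X_n^\alpha<\infty$ by~\eqref{delta}.

Third, take $\varrho$ small and then $n_0$ large. Inside $\cR_n$, a beam of level $n$ deviates from its tube by $O(\varrho^{1/2}+V_n)$ in normalized variables. At each point of the tube it contains all velocities $|v-e|<\varrho$. The beams of the other levels meet $\cR_n$ only in the chosen neighborhoods of its walls, for the following reasons.
\begin{itemize}
\item Among the absorbers of coarser levels, only the inner wall of level $n-1$ comes near $\cR_n$. There it coincides with the outer wall of level $n$.
\item Beams travel almost perpendicularly to $e_1$, and they cross $\cR_n$ in a time $O(X_n)\ll T_{n+1}$. So those of levels $j\ge n+2$ pass through the hole.
\item For the same reason, those of level $n+1$ pass through the hole and the neighborhood of the inner wall.
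\end{itemize}
In particular $\bar\ell\le CH_n$ on $\cR_n$.

The datum, at time $t_{\rm in}=-t_0T_{n_0}$, is
\begin{equation}\label{datum}
f_0=\ell^\lambda(t_{\rm in})+A_{n_0}A_*1_{\{|x|_\infty\le(K-2)X_{n_0},\ |v|\le3V_{n_0}\}}.
\end{equation}
For every choice of the intensities it is compactly supported and belongs to $L^p$.

\subsection{Decomposition of the solution}
We look for $f=\ell+g+r$, where $g=\sum g_n$ and $g_n$ is supported in $\cR_n$. With $\chi_n$ the indicator function of $\{|v|\le V_n^{1-\kappa/(2k)}\}$, we solve
\begin{equation}\label{system}
\begin{aligned}
(D+L(f))\ell&=0,\\
(D+L(f))g_n&=Q^+(g_n)+2\chi_nQ^+(g_n,r)\quad\text{in }\cR_n,\\
(D+L(f))r&=Q^+(\ell+r)+2Q^+(g,\ell)+2\sum_n(1-\chi_n)Q^+(g_n,r).
\end{aligned}
\end{equation}
Initially $\ell$ and $g_{n_0}$ are the two terms of~\eqref{datum}, and $r=0$. Particles change their label according to three rules.
\begin{itemize}
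\item At $t=-t_0T_{n+1}$, the part of $g_n$ in $|x|_\infty\le(K-\frac12)X_{n+1}$ becomes the datum of $g_{n+1}$.
\item At $t=T_{n+1}$, all of $g_{n+1}$ is added to $g_n$. This is the incoming signal of level $n$.
\item Whenever a line leaves $\cR_n$ in any other way, the value of $g_n$ on it is added to $r$.
\end{itemize}
There is no other inflow for $g_n$. The sum $f$ then solves the Boltzmann equation. Put
\[
\sw=|v|^{-\mu/2}(1+|x|^2+|v|^2)^{-5}.
\]

\begin{prop}\label{boot}
Let $n_0$ be large. Consider a non-negative solution of~\eqref{system} up to a time $t'\le T_{n_0}$. Suppose that all levels are tuned and that all incoming signals satisfy $\|h\|\le\ve_0$. If $r\le\sw$, and $\|g_n\|\le2C^*$ in normalized variables, then each $g_n$ satisfies the hypotheses of Proposition~\ref{level}. Moreover $\|g_n\|\le C^*$ and $r\le\sw/2$.
\end{prop}
\begin{proof}
We first verify (A1)--(A3). We have $L(\sw)\le C$, $I\sw\le C\lr v^{2\kappa-3}$ and $L(g_n)\le C/T_n$. By~\eqref{thin}, along a line of a beam,
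\[
\int L(f)dt\le CT_{n_0}+C\sum_nV_n+C\sum_nH_nX_n^\alpha\le1 .
\]
Thus $\ell^\lambda/3\le\ell\le\ell^\lambda$. In normalized variables $g_n$ solves~\eqref{abs} with $a=T_nL(\ell+r)$. On a tube of full intensity, $a\ge cT_nH_n\ge\Lambda_n$ for physical speeds at most one. Outside the neighborhoods in (A3), $a\le CT_n\le\eta$. So (A2) and (A3) hold with $\Lambda=\Lambda_n$.

By~\eqref{Carl} and~\eqref{Pi}, the normalized source satisfies
\[
F\le CV_n^\kappa|g_n|_{20}\,\chi_n\le CV_n^{\kappa/2}|g_n|_{20}\lr v^{-k},
\]
which gives (A1). Condition~\eqref{good} holds for $n_0$, and it passes from $n$ to $n+1$ by (b). Hence $\|g_n\|\le C^*$.

It remains to bound $r$. Along a line, $\sw$ changes by a bounded factor. By Lemma~\ref{wall} and~\eqref{delta}, the value passed from $g_n$ to $r$ is at most $CA_nV_n^5\lr v^{-20}\le CV_n\sw$. This happens at most three times on each line for each $n$.

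The last factor of $\sw$ at $v_*'$ is at most $\lr{v'}^{10}$ times its value at $v$. So~\eqref{Carl} and~\eqref{Pi} give, for $0\le\beta\le\alpha$,
\begin{equation}\label{Qw}
Q^+(f,|v|^\beta\sw)\le C|v|^{\kappa+\beta}\,\sw\,I(\lr v^{10}f).
\end{equation}
For $Q^+(\sw)$ we instead take that factor from the faster incoming particle. This gives $Q^+(\sw)\le C|v|^\kappa\sw I\sw\le C\sw$.

Next, $|v|^\kappa I(\lr v^{10}g_n)\le CT_n^{-1}\lr{v/V_n}^\gamma$, and $\ell\le CH_n|v|^\alpha\sw$ on $\cR_n$. Using~\eqref{Qw} with $\beta=0$ and with $\beta=\alpha\le|\gamma|$, we obtain
\[
(1-\chi_n)Q^+(g_n,r)+Q^+(g_n,\ell)\le CT_n^{-1}\big(V_n^{|\gamma|\kappa/(2k)}+H_nV_n^\alpha\big)\sw .
\]
These sources act during a time at most $2T_n$.

Finally, $r+\sum_{j\le n}\bar\ell_j\le CH_n\sw$. So~\eqref{thin} and~\eqref{Qw} give
\[
Q^+\Big(\bar\ell_n,\ r+\sum_{j\le n}\bar\ell_j\Big)\le CH_n^2X_n^\alpha\big(|v|/|x|\big)^\alpha\sw .
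\]
Since $\alpha<1$, the time integral of $(|v|/|x|)^\alpha$ along a line is bounded. Altogether
\[
r\le C\Big(T_{n_0}+\sum_{n\ge n_0}\big(V_n+V_n^{|\gamma|\kappa/(2k)}+H_n^2V_n^\alpha\big)\Big)\sw\le\sw/2 .\qedhere
\]
\end{proof}

We use~\eqref{system} on intervals $[t_{\rm in},t']$ with $t'<0$, and for $t\ge0$ with only finitely many levels kept. In both cases finitely many $g_n$ are present. By~\eqref{thin}, $L(\bar\ell)$ and $Q^+(\bar\ell,\bar\ell+\sw)/\sw$ are then bounded.

Picard iteration, with $g_n/\lr v^{-k}$, $r/\sw$ and $\ell/\bar\ell$ bounded, therefore gives local non-negative solutions. Here the changes of label are bounded linear operations, and $r$ acts on $g_n$ only through a time integral. By the usual continuity argument, the solution persists, with the bounds of Proposition~\ref{boot}, as long as the levels are tuned and the signals satisfy $\|h\|\le\ve_0$.

The collision frequencies are bounded and changes of label preserve mass. So the components depend continuously in $L^1$ on the data in $L^1$, by Gronwall's lemma.

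All these solutions are bounded by
\[
\mathbf F=\bar\ell+\sw+C^*\sum_nA_n\lr{v/V_n}^{-k}1_{\cR_n}.
\]
Up to a constant, the $n$th term has $L^s$ norm $(\tau^{3-s}\theta^{6-s\mu})^{n/s}$. Also $\sw\in L^s$, because $s\mu/2<3$. Thus the functions $\mathbf F(t)^s+(\lr x^2+\lr v^3)\mathbf F(t)$ are uniformly integrable. The frequency $L(\mathbf F)$ is bounded away from $t=0$. Moreover, with $\mathbf G=\lr v^2\mathbf F$,
\begin{equation}\label{integrable}
\iiint\mathbf G\,L(\mathbf G)\,dtdxdv<\infty .
\end{equation}
Indeed, $L(\lr v^2\sw)$ is bounded. The remaining terms with $g_n$ contribute $O(H_nA_nV_n^3X_n^3)$. The interaction of $\bar\ell_n$ with $\bar\ell_j$, $j\le n$, contributes $O(H_n^2X_n^2)$. By~\eqref{integrable}, both $\lr v^2\mathbf FL(\mathbf F)$ and $\lr v^2Q^+(\mathbf F)\le Q^+(\mathbf G)$ are integrable.

\subsection{The solution before the singular time}
The beams of later levels are present from the start, so all the intensities must be chosen together. They form a point $\lambda$ of the Hilbert cube, and $f_0\in L^1$ depends continuously on it.

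The numbers $\phi_{n,i}(\lambda)$ of level $n$ are defined, bounded and continuous on the open set where all earlier levels are tuned. Let $\zeta\geq0$ be continuous, equal to $1$ on $[-1,1]$, and supported in $(-2,2)$. Then
\[
\tilde\phi_{n,i}=\phi_{n,i}\prod_{j<n}\prod_{i'}\zeta(\phi_{j,i'}/\sqrt\eta),
\]
extended by zero, is continuous on the whole cube. By the Schauder--Tychonoff theorem, the map
\[
\lambda_{n,i}\longmapsto\min\big(1,\max(0,\lambda_{n,i}+\tilde\phi_{n,i}(\lambda))\big)
\]
has a fixed point. Suppose that $|\phi_{j,i'}|\le\sqrt\eta$ there for all $j<n$. Then $\tilde\phi_{n,i}=\phi_{n,i}$. This number can be positive only if $\lambda_{n,i}=1$, and negative only if $\lambda_{n,i}=0$. By~\eqref{sign}, $|\phi_{n,i}|\le\sqrt\eta$. By induction all levels are tuned.

We fix this $\lambda$, and with it the datum~\eqref{datum}. The solution exists on $[t_{\rm in},0)$. By~\eqref{integrable}, it and its components have limits in $L^1$ as $t\uparrow0$.

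\subsection{The solutions after the singular time}
Let $N>n_0+J$. At $t=0$ discard $g_n$ and the beams of level $n$ for all $n>N$, and continue~\eqref{system}. At $t=T_{N+1}$ give level $N$ the artificial signal $h_{N+1}=yh^0$, where $0\le y\le1$. The proof of Proposition~\ref{boot} is not affected by these changes.

Let $h_n$ be the normalized value of $g_n(T_n)$. By (S1), if $m(h_j)\le m_0$ for all $j>n$, then $h_n$ is defined and admissible. It depends continuously on $y$.

The set of $y$ for which $m(h_n)<m_0$ for all $n_0\le n\le N+1$ is relatively open. It contains $0$ by (S2), and it does not contain $1$. Let $y_*$ be the least point outside it. For $y=y_*$ we have $m(h_n)\le m_0$ for all $n$, with equality for some $n$.

We claim that this $n$ is $n_0$. Otherwise $h_n$ enters level $n-1$. If that level is linear, then $m(h_{n-1})>m_0$ by (d). If it is quadratic, then $m(h_{n-1})\ge m_1$ by (e), and $J$ linear levels follow. Each multiplies $m$ by at least $3/2$, so $m_0$ is again exceeded. This proves the claim.

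Thus $m(h_{n_0})$ passes continuously from a value at most $m_0/2$ to the value $m_0$ as $y$ runs through $[0,y_*]$. Let $\mathcal M(f)$ be the number $m(f(T_{n_0}))$, computed in the normalized variables of level $n_0$. The beams do not contribute to it, and the contribution of $r$ is less than $m_0/10$ for $n_0$ large. Hence for each $z\in[0,1]$ there is $y$ such that the resulting solution $f^{z,N}$ satisfies
\begin{equation}\label{sep}
\mathcal M(f^{z,N})=(2+z)m_0/3 .
\end{equation}

\subsection{Proof of Theorems~\ref{result1} and~\ref{result2}}
Let $N\to\infty$. We have $f^{z,N}\le\mathbf F$ and $f^{z,N}(0)\to f(0)$ in $L^1$. The mass of the artificial signal tends to zero. By~\eqref{integrable}, the collision terms have an integrable majorant. So a subsequence converges weakly in $L^1$, at every time, to some $f^z\le\mathbf F$. As in~\cite{DL89}, velocity averaging gives the weak convergence of the gain and loss terms to those of $f^z$.

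Join $f^z$ to the solution already found for $t\le0$. We obtain a mild solution on $[t_{\rm in},T_{n_0}]$ with datum~\eqref{datum}. It has the required integrability and is continuous in $L^1$. By the bounds on $\mathbf F$, it is continuous in $L^s$, its entropy is continuous, and (iii) holds. The identity~\eqref{sep} passes to the limit and gives (ii). Lemma~\ref{WS} gives (i).

On a compact time interval which does not contain $0$, Lemma~\ref{WS} shows that $f^z$ equals the DiPerna--Lions solution with the same initial value. So it satisfies the entropy inequality there. By continuity of the entropy and monotone convergence of the dissipation, the inequality also holds across $t=0$. The existence theorem of~\cite{DL89,DL91} extends $f^z$ beyond $T_{n_0}$. A translation in time completes the proof of Theorem~\ref{result1}.

For Theorem~\ref{result2}, take the common value of the $f^z$ at the singular time as the datum. If two of these solutions agreed at some later time, then by (iii) and Lemma~\ref{WS} they would agree at the final time. This contradicts (ii). \qed

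\end{document}
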